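\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,amscd}

\theoremstyle{definition}
\newtheorem{Defn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{Lemma}[Defn]{Lemma}
\newtheorem{prop}[Defn]{Proposition}
\newtheorem{theorem}[Defn]{Theorem}
\newtheorem{Corollary}[Defn]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[Defn]{Remark}
\newtheorem{Example}[Defn]{Example}

\newcommand{\Cosp}{\mathsf{Cosp}}
\newcommand{\Ker}{\mathrm{Ker}\,}
\newcommand{\Cok}{\mathrm{Cok}\,}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\od}{\mathrm{odd}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}

\title[Non-semisimple TQFT's induced by Brown functors]{Non-semisimple TQFT's induced by Brown functors without a finite volume}
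\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the path-integral of Brown functors beyond the case of a finite volume.
From a homology theory with finitely generated coefficients, we construct a homotopy-theoretic TQFT (HTQFT) over the integers with values in supermodules of finite rank.
A gauged variant is a finite-dimensional TQFT in every dimension, defined on all cobordisms, whose partition function is a weighted sum of powers of Reidemeister torsions.
These theories classify lens spaces and separate h-cobordant manifolds in every dimension $n\geq5$.
They also separate stably diffeomorphic non-orientable manifolds in every even dimension $n\geq4$, which no semisimple theory can do.
In the opposite direction, we classify the HTQFT's with values in ordinary vector spaces over an algebraically closed field of characteristic zero: each is the weighted path-integral of a unique space with finite homotopy groups.
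\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper has two aims: to construct path-integrals over infinite groups of fields, and to determine when nothing beyond the finite path-integral exists.
We work in the setting of Kim \cite{Kim}.
An {\it HTQFT} is a symmetric monoidal functor on the category $\Cosp=\Cosp^\simeq_{\leq\infty}(\mathsf{CW}^{\mathsf{fin}}_\ast)$ of pointed finite CW-spaces and homotopy classes of cospans, with the wedge sum.
An {\it $n$-TQFT} is a symmetric monoidal functor on the category of all unoriented smooth $n$-cobordisms.
An HTQFT induces an $n$-TQFT for every $n$ through $M\mapsto M^+=M\amalg\{\mathrm{pt}\}$.

Kim's path-integral applies to a Brown functor valued in bicommutative Hopf algebras with a {\it finite volume}, i.e. of finite dimension invertible in the ground field.
This excludes integral homology, K-theory, and $p$-torsion in characteristic $p$.
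A finiteness condition is shared by all finite path-integrals \cite{FQ} \cite{Quinn} \cite{RSP}, and the resulting theories see a limited part of topology.
Reutter \cite{Reu} and Reutter and Schommer-Pries \cite{RSP} prove that a semisimple even-dimensional TQFT, with values in vector spaces or super vector spaces, cannot separate stably diffeomorphic manifolds.
They point out that this class contains all the examples known to them above dimension two.
See \cite{Novey} \cite{GRW} for further limitations.

Our first theorem removes the finite volume condition for group-valued Brown functors (see Theorem \ref{thm:periodic}).
For an abelian group $A$, let $tA$ be the torsion subgroup and $\bar A=A/tA$.
We write $T^\vee$ for the Pontryagin dual of a finite abelian group $T$.

\vspace{3mm}
{\bf Theorem.}
Let $E$ be a Brown functor valued in finitely generated abelian groups such that $E\circ\Sigma\cong E$.
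Over any commutative ring $k$, there is an HTQFT valued in free supermodules of finite rank with
\[
Z(K)=\Big(\Lambda(\bar A\otimes k)\otimes k^{(tA)^\vee}\otimes k[tA]\Big)^{\otimes2},\qquad A=E(K).
\]
Its value on $(\ast\to L\leftarrow\ast)$ is $|E(L)|^2$ if $E(L)$ is finite, and $0$ otherwise.
\vspace{3mm}

This applies to total integral homology and to K-theory.
A variant applies to each degree of any homology theory with finitely generated coefficients (Corollary \ref{cor:general}).
The induced TQFT's are non-semisimple in general.
We know no earlier non-semisimple TQFT of characteristic zero and dimension at least four in the literature.

The main theorem is obtained by changing the measure on the odd variables and gauging a finite group (see Theorem \ref{thm:torsion}).
The result is no longer homotopy invariant.

\vspace{3mm}
{\bf Theorem.}
Let $G$ be a finite group and $N$ a $\ZZ G$-lattice.
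Let $N\otimes\CC=V\oplus V'$, where $\det V$ is trivial and every simple summand of $V$ occurs in $V'$.
For every $n$ there is an $n$-TQFT, valued in finite-dimensional complex super vector spaces, whose value on a closed manifold is
\[
Z(M)=\sum_{[P]}\frac{|H_\ast(M;N_P)|^2}{|\Aut P|}\;\tau(M;V_P)^{-2}.
\]
Here $\tau$ is the Reidemeister torsion, and $P$ runs over the principal $G$-bundles for which $H_\ast(M;N_P)$ is finite.
\vspace{3mm}

In characteristic $p$ there is a parallel theory with values in ordinary vector spaces, built from the Hopf algebra $k[x]/(x^p)$.
The following applications are Theorems \ref{thm:lens}, \ref{thm:hcob} and \ref{thm:stable}.

\vspace{3mm}
{\bf Theorem.}
These TQFT's separate any two non-diffeomorphic lens spaces.
For each $n\geq5$, one of them takes infinitely many values on a single h-cobordism class of closed $n$-manifolds.
For each even $n\geq4$, one of them separates two stably diffeomorphic closed $n$-manifolds.
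\vspace{3mm}

Thus a finite-dimensional TQFT can detect simple homotopy type, and semisimplicity cannot be removed from the unoriented case of \cite[Theorem A]{RSP} in any even dimension $n\geq4$.
Our even-dimensional examples are non-orientable, and we do not settle the oriented case.

The last theorem shows that, for HTQFT's, one cannot leave the finite path-integral without odd variables or positive characteristic (see Theorem \ref{thm:class}).
It assumes no semisimplicity, positivity or extension to corners.

\vspace{3mm}
{\bf Theorem.}
Let $k$ be an algebraically closed field of characteristic zero.
A renormalized path-integral gives a bijection
\[
\{(B,w)\}/\simeq\;\longrightarrow\;\{\mathsf{Vec}_k\text{-valued HTQFT's}\}/\cong ,
\]
where $B$ is a pointed CW-space whose $\pi_0$ and homotopy groups are finite, and $w$ is a function $\pi_0B\to k^\ast$.
\vspace{3mm}

Reidemeister torsion appears as a partition function already in Schwarz \cite{Schwarz}.
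Functorial versions are known on decorated $3$-cobordisms \cite{BCGP} and in the BV-BFV formalism \cite{CMR}.
The use of the exterior algebra of homology is due to Frohman and Nicas \cite{FN}; see also \cite{Don} \cite{Kerler}.
Their theory satisfies the gluing law only along connected surfaces.
We add two ingredients to it.
We use all homological degrees at once, so that the two sides of the gluing law vanish simultaneously.
We also insert the torsion subgroups, although $tE$ is not a Brown functor, and they cancel the remaining scalar.
This cancellation is modelled on Kim's inversion formula \cite{Kim}.
In positive characteristic, other non-semisimple homotopy invariant theories are implicit in the ambidexterity of Morava K-theory \cite{HL}.

The classification is a converse to Quinn's finite total homotopy TQFT \cite{Quinn}, in the spirit of the characterization of graph homomorphism numbers in \cite{FLS}.
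Its proof combines Deligne's theorem \cite{Del} with the dimension reduction.
Classifications of once-extended TQFT's on manifolds have been announced by Reutter, with Johnson-Freyd, Schommer-Pries and Snyder \cite{ReuTalk}.
The view of the Hopf algebras attached to spheres as homotopy groups is also used by Johnson-Freyd and Reutter.

The contents are arranged in the following way.
Section \ref{sec:int} computes integrals for three kinds of Hopf algebras.
Section \ref{sec:htqft} constructs the HTQFT's.
Subsection \ref{sub:gauge} constructs the torsion TQFT's, and subsections \ref{sub:lens} and \ref{sub:hcob} apply them to manifolds.
Section \ref{sec:class} proves the classification.

\section{Integrals without a normalization}
\label{sec:int}

In this section, we replace the normalized integrals of \cite{Kim} by adjoints with respect to Frobenius forms.
Let $k$ be a commutative ring.

\subsection{Integrals along homomorphisms}

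\begin{Defn}
A {\it Frobenius algebra} is a supercommutative $k$-superalgebra, free of finite rank, with an even linear form $\epsilon$ such that $\epsilon(ab)$ is a perfect pairing.
Let $f_\ast$ be an algebra homomorphism between Frobenius algebras.
The {\it integral along $f_\ast$} is the map $f^!$ in the opposite direction defined by
\[
\epsilon(f^!(b)\,a)=\epsilon(b\,f_\ast(a)).
\]
\end{Defn}

Integrals are compatible with compositions and tensor products, and $f^!(b\,f_\ast a)=f^!(b)\,a$.
If $f_\ast$ is an isomorphism which preserves $\epsilon$, then $f^!=f_\ast^{-1}$.
We name the arrows of a commutative square as follows.
\begin{equation}
\label{square}
\begin{CD}
B @>g>> D\\
@AfAA @AAg'A\\
A @>>f'> C
\end{CD}
\end{equation}

\begin{Defn}
A square of Frobenius algebras is {\it admissible} if $g'^!g_\ast=f'_\ast f^!$.
Equivalently, for all $b\in B$ and $c\in C$,
\begin{equation}
\label{adm}
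\epsilon_D(g_\ast b\cdot g'_\ast c)=\epsilon_A(f^!b\cdot f'^!c).
\end{equation}
\end{Defn}

\begin{Defn}
Let $\Phi$ be a functor from an additive category, with chosen direct sums, to Frobenius algebras and algebra homomorphisms.
Suppose that $\Phi(0)=k$ and $\Phi(A\oplus B)=\Phi(A)\otimes\Phi(B)$, compatibly with the forms.
Let $\delta_A\in\Phi(A)$ be the integral of $1$ along $\Phi(A)\to\Phi(0)$.
A complex $A\xrightarrow{u}B\xrightarrow{v}D$ is {\it balanced} if
\[
u_\ast\delta_A=v^!1 .
\]
We call $\Phi$ {\it exponential} if $A\xrightarrow{(1,-1)}A\oplus A\xrightarrow{+}A$ is balanced for every $A$.
\end{Defn}

\begin{Lemma}
\label{lem:balanced}
Let $\Phi$ be exponential.
If the complex $A\xrightarrow{u}B\oplus C\xrightarrow{v}D$ of a square (\ref{square}), with $u=(f,-f')$ and $v=g+g'$, is balanced, then $\Phi$ of the square is admissible.
\end{Lemma}
\begin{proof}
The left side of (\ref{adm}) is $\epsilon(v^!1\cdot(b\otimes c))$.
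Since $\Phi$ is exponential, we have $\epsilon_A(aa')=\epsilon((1,-1)_\ast\delta_A\cdot(a\otimes a'))$.
So the right side of (\ref{adm}) is
\[
\epsilon\big((1,-1)_\ast\delta_A\cdot(f\oplus f')^!(b\otimes c)\big)=\epsilon(u_\ast\delta_A\cdot(b\otimes c)).\qedhere
\]
\end{proof}

\subsection{Three exponential functors}

\begin{Example}
\label{ex:S}
Let $H$ be a free $k$-module of finite rank with a generator $\omega$ of $\det H$.
Morphisms of such objects are arbitrary linear maps.
Choose a basis and write $\omega=c\,h_1\wedge\cdots\wedge h_r$.
We consider two cases.
\begin{enumerate}
\item[(a)]
Put $e=2$, $S(H)=\Lambda(H\oplus H)$ and $\delta=c^e\prod_i(h_i,0)(0,h_i)$.
\item[(b)]
If $k$ is a field of characteristic $p$, put $e=p-1$, $S(H)=\mathrm{Sym}(H)/(h^p;h\in H)$ and $\delta=c^e\prod_ih_i^{p-1}$.
This algebra is purely even.
\end{enumerate}
The top degree of $S(H)$ is a line on which $GL(H)$ acts by $\det^e$.
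Hence $\delta$ depends only on $\omega^{\otimes e}$.
Let $\epsilon$ be the coefficient of $\delta$ in the top degree.
\end{Example}

\begin{Example}
For a finite abelian group $T$, let $F(T)=k^{T^\vee}$, with $\epsilon$ the sum of all values.
Let $R(T)=k[T]$, with $\epsilon$ the coefficient of the neutral element.
Both are covariant in $T$.
\end{Example}

\begin{Lemma}
\label{lem:table}
The functors $S,F,R$ are exponential.
For a sequence $\bullet\xrightarrow{u}\bullet\xrightarrow{v}\bullet$ which is exact in the middle, the following hold.
\begin{enumerate}
\item
For $S$ over a field, $u_\ast\delta=0$ if $u$ is not injective, and $v^!1=0$ if $v$ is not surjective.
If the sequence is short exact, define $c$ by $u(\omega')\wedge\tilde\omega''=c\,\omega$, where $\omega',\omega,\omega''$ are the three generators and $\tilde\omega''$ lifts $\omega''$.
Then $u_\ast\delta=c^e\,v^!1$.
\item
For $F$, we have $v^!1=|\Cok v|\cdot u_\ast\delta$.
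\item
For $R$, we have $u_\ast\delta=|\Ker u|\cdot v^!1$.
\end{enumerate}
\end{Lemma}
\begin{proof}
(1) If $u$ is not injective, compute $\delta$ in a basis containing a vector of the kernel.
If $v$ is not surjective, the image of $v_\ast$ has no component in the top degree.
In the short exact case, multiplication by $u_\ast\delta$ kills the ideal generated by the image of $u$.
Comparison of the top degrees gives $\epsilon(u_\ast\delta\cdot a)=c^e\epsilon(v_\ast a)$.

Let $J$ be the image of $u$.
In (2), $u_\ast\delta$ is the indicator function of the characters vanishing on $J$.
The value of $v^!1$ at a character is the number of its factorizations through $v$.
This is $|\Cok v|$ for those characters and $0$ for the others.
In (3), $\delta$ is the sum of all group elements, and $v^!1$ is the sum of the elements of $J$.

Applied to $A\to A\oplus A\to A$, these formulae show that the functors are exponential.
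For $S$ in case (a) over a ring, this follows by base change from $\ZZ\subset\QQ$.
\end{proof}

\subsection{Finitely generated abelian groups}

\begin{Defn}
Let $A$ be a finitely generated abelian group.
The lattice $\bar A$ determines a generator of $\det(\bar A\otimes k)$ up to sign.
Using case (a) of Example \ref{ex:S}, we define a pair of exponential functors by
\[
\hat\Phi(A)=S(\bar A\otimes k)\otimes F(tA)^{\otimes2},\qquad\check\Phi(A)=R(tA)^{\otimes2}.
\]
\end{Defn}

\begin{prop}
\label{prop:fg}
Let $A\xrightarrow{u}B\xrightarrow{v}D$ be exact.
\begin{enumerate}
\item
For $\hat\Phi$, we have $u_\ast\delta=0$ if $\Ker u$ is infinite, and $v^!1=0$ if $\Cok v$ is infinite.
\item
If both groups are finite, then $v^!1=|\Cok v|^2u_\ast\delta$ for $\hat\Phi$, and $u_\ast\delta=|\Ker u|^2v^!1$ for $\check\Phi$.
\end{enumerate}
In particular, if $\Ker u\cong\Cok v$, then the sequence is balanced for $\hat\Phi\otimes\check\Phi$.
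\end{prop}
\begin{proof}
All the identities come by base change from identities in free $\ZZ$-modules, so we may take $k=\QQ$.
Part (1) follows from Lemma \ref{lem:table} (1).

For (2), regard the sequence as a complex $C$ in degrees $0,1,2$, and consider $0\to tC\to C\to\bar C\to0$.
We have $H^1C=0$, and $H^0\bar C=0$ because $\Ker u$ is finite.
Hence $H^1(tC)=0$ and $H^0(tC)=\Ker u$.
This gives the claim for $\check\Phi$.
We also obtain an exact sequence of finite groups
\[
0\to H^1\bar C\to H^2(tC)\to\Cok v\to H^2\bar C\to0 .
\]
The constant $c$ of the short exact sequence $\bar C\otimes\QQ$ is $\pm|H^1\bar C|/|H^2\bar C|$, which equals $\pm|H^2(tC)|/|\Cok v|$.
Lemma \ref{lem:table} now gives
\[
v^!1=c^{-2}|H^2(tC)|^2u_\ast\delta=|\Cok v|^2u_\ast\delta
\]
for $\hat\Phi$.
\end{proof}

\section{Construction of HTQFT's}
\label{sec:htqft}

In this section, we describe HTQFT's in terms of Frobenius algebras and apply Proposition \ref{prop:fg} to Mayer-Vietoris sequences.

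\subsection{HTQFT's and Frobenius algebras}

\begin{Lemma}
\label{lem:frob}
Let $Z$ be a functor from the homotopy category of pointed finite CW-spaces to Frobenius algebras, with $Z(\ast)=k$.
Suppose that wedge sums go to tensor products of Frobenius algebras, that homotopy equivalences preserve the forms, and that homotopy pushout squares go to admissible squares.
Then
\[
Z(K_0\xrightarrow{f_0}L\xleftarrow{f_1}K_1)=f_1^!\circ f_{0\ast}
\]
defines an HTQFT.
Over a field, every HTQFT valued in (super) vector spaces has this form.
\end{Lemma}
\begin{proof}
Cospans are composed by homotopy pushouts, so admissibility is the composition law.
The other hypotheses say that $Z$ is well-defined and symmetric monoidal.

Conversely, every $K$ is a commutative Frobenius algebra object of $\Cosp$, with product the fold map and form $(K=K\leftarrow\ast)$.
A map $f:K\to L$ gives an algebra homomorphism $(K\to L=L)$.
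Its adjoint is $(L=L\leftarrow K)$, since both sides of the defining identity are the cospan $(L\vee K\to L\leftarrow\ast)$.
The required properties are then identities in $\Cosp$.
\end{proof}

\subsection{Path-integrals of finitely generated Brown functors}

As in \cite{Kim}, a {\it Brown functor} is a covariant homotopy functor which sends wedge sums to direct sums, and sends a homotopy pushout square to a square whose complex is exact in the middle.

\begin{theorem}
\label{thm:periodic}
Let $E$ be a Brown functor valued in finitely generated abelian groups, with $E\circ\Sigma\cong E$.
Then $Z_E(K)=\hat\Phi(E(K))\otimes\check\Phi(E(K))$ is an HTQFT over any commutative ring.
Its value on $(\ast\to L\leftarrow\ast)$ is $|E(L)|^2$ if $E(L)$ is finite, and $0$ otherwise.
\end{theorem}
\begin{proof}
For a homotopy pushout $L''=L\cup_KL'$, the cofibre of $L\vee L'\to L''$ is $\Sigma K$.
So we have an exact sequence
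\[
E(K)\xrightarrow{u}E(L)\oplus E(L')\xrightarrow{v}E(L'')\to E(\Sigma K)\to E(\Sigma L)\oplus E(\Sigma L').
\]
The last map is identified with $\pm u$, and hence $\Cok v\cong\Ker u$.
Apply Proposition \ref{prop:fg} and Lemmas \ref{lem:balanced} and \ref{lem:frob}.
The value on $(\ast\to L\leftarrow\ast)$ is $\epsilon(1)$, which is as stated.
\end{proof}

\begin{Example}
\label{ex:periodic}
We may take $E=\widetilde H_\ast=\bigoplus_q\widetilde H_q(-;\ZZ)$, or $E=\widetilde K_0\oplus\widetilde K_1$.
For $k=\QQ$ and $n\geq2$, the induced $n$-TQFT assigns to $S^{n-1}$ a super vector space with a nonzero odd part.
The pair of pants product is supercommutative, so odd elements are nilpotent and the TQFT is not semisimple.
For $E=\bigoplus_q\widetilde H_q(-;\FF_p)$ there are no odd variables, and the algebras $Z_E(S^n)$ are non-reduced in characteristic $p$.
\end{Example}

\begin{Corollary}
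\label{cor:general}
Let $\widetilde E_\bullet$ be a reduced homology theory whose coefficient groups are finitely generated, and let $q\in\ZZ$.
Then
\[
Z(K)=Z_{\widetilde H_\ast}(K)\otimes\hat\Phi(\widetilde E_q(K))\otimes\check\Phi(\widetilde E_{q-1}(K))
\]
is an HTQFT over any commutative ring.
\end{Corollary}
\begin{proof}
Consider the complex of a homotopy pushout.
If $u$ is not injective in rational homology, the first factor makes both $u_\ast\delta$ and $v^!1$ vanish.
Otherwise $u$ is injective on $\widetilde E_\bullet\otimes\QQ$, so that its kernel is finite in each degree.
The cokernel of $v$ in degree $q$ is the kernel of $u$ in degree $q-1$.
So the two scalars in Proposition \ref{prop:fg} (2) agree, and the complex is balanced.
\end{proof}

\begin{remark}
For stable homotopy in degree $q>0$, the construction of \cite{Kim} is restricted to complexes of dimension less than $q$.
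Corollary \ref{cor:general} has no such restriction.
\end{remark}

\section{TQFT's induced by Reidemeister torsion}

In this section, we prove the main theorem and study the resulting invariants of closed manifolds.

\subsection{Gauging}
\label{sub:gauge}

\begin{Defn}
A {\it torsion datum} consists of a finite group $G$, a $G$-module $N$ and a $G$-invariant decomposition $N\otimes k=V\oplus V'$.
We require that $\det V$ is trivial, that every simple summand of $V$ occurs in $V'$, and that one of the following holds.
\begin{enumerate}
\item[(a)]
$k=\CC$ and $N$ is a $\ZZ G$-lattice.
\item[(b)]
$k=\overline{\FF}_p$ with $p\nmid|G|$, and $N$ is a finite-dimensional $\FF_pG$-module.
\end{enumerate}
We use $S$ and $e$ from the corresponding case of Example \ref{ex:S}.
\end{Defn}

Fix a torsion datum and a basis of $V$.
Let $K$ be a compact smooth manifold with a principal $G$-bundle $P$, and denote the associated local systems by $N_P$, $V_P$ and so on.
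A triangulation gives a basis of $C_\ast(K;V_P)$.
The canonical isomorphism between the determinant of a complex and that of its homology yields the {\it Reidemeister torsion}
\[
\tau(K;V_P)\in\det H_\ev(K;V_P)\otimes\det H_\od(K;V_P)^{-1}.
\]
Up to sign it is independent of all choices, invariant under simple homotopy equivalences, and multiplicative in short exact sequences of based complexes \cite[\S\S3, 7--9]{Milnor}.
It is a number if the homology vanishes.
In this convention, the circle with holonomy $\zeta$ has torsion $(\zeta-1)^{-1}$.

\begin{theorem}
\label{thm:torsion}
For every $n$, a torsion datum determines an $n$-TQFT $Z$.
It is valued in finite-dimensional super vector spaces in case (a), and in finite-dimensional vector spaces in case (b).
For a closed $n$-manifold $M$,
\begin{equation}
\label{partition}
Z(M)=\sum_{[P]\,:\,H_\ast(M;N_P\otimes k)=0}\frac{|H_\ast(M;N_P)|^2}{|\Aut P|}\;\tau(M;V_P)^{-e}.
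\end{equation}
\end{theorem}
\begin{proof}
{\it Step 1: the algebra of a fixed bundle.}
Put
\[
H(K,P)=H_\ev(K;(N_P\otimes k)\oplus V_P)\oplus H_\od(K;V'_P).
\]
Up to sign, we have a canonical isomorphism
\[
\det H(K,P)\cong\det H_\ast(K;N_P\otimes k)\otimes\det H_\ev(K;V_P)\otimes\det H_\od(K;V_P)^{-1},
\]
where $H_\ast$ is the ungraded sum of all the homology groups.
The first factor has a generator $\omega_N$, given by a basis of $\overline{H_\ast(K;N_P)}$ in case (a) and by an $\FF_p$-basis of $H_\ast(K;N_P)$ in case (b).
Equip $H(K,P)$ with
\[
\omega=\omega_N\otimes\tau(K;V_P).
\]
Then $\omega^{\otimes e}$ is well-defined.
In case (b), let $\Phi(K,P)=S(H(K,P))$.
In case (a), let
\[
\Phi(K,P)=S(H(K,P))\otimes F(T)^{\otimes2}\otimes R(T)^{\otimes2},\qquad T=tH_\ast(K;N_P).
\]
These algebras are functorial in bundle maps, and disjoint unions go to tensor products.
A bundle map over a simple homotopy equivalence preserves the forms.

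{\it Step 2: gluing with a fixed bundle.}
Let $W''=W\cup_YW'$ be a composition of cobordisms with a $G$-bundle.
We show that $\Phi$ of this square is admissible.
By Lemma \ref{lem:balanced}, it suffices to show that its Mayer-Vietoris complex is balanced.

Suppose that a connecting map $H_{i+1}(W'';U_P)\to H_i(Y;U_P)$ is nonzero for some simple summand $U$ of $N\otimes k$.
The module $U$ occurs both in $(N\otimes k)\oplus V$ and in $V'$.
Therefore, on the spaces $H(-,P)$, the map $u$ is not injective and the map $v$ is not surjective.
Both $u_\ast\delta$ and $v^!1$ vanish by Lemma \ref{lem:table}.

Otherwise the Mayer-Vietoris sequences for $V$ and $V'$ are short exact in every degree.
Apply the multiplicativity of torsion \cite[Theorem 3.2]{Milnor} to
\[
0\to C_\ast(Y;V_P)\to C_\ast(W;V_P)\oplus C_\ast(W';V_P)\to C_\ast(W'';V_P)\to0 .
\]
It says that the factors $\tau$ contribute $\pm1$ to the constant $c$ of Lemma \ref{lem:table} (1).
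So $c$ equals, up to sign, the constant computed from the generators $\omega_N$.
In case (b) it lies in $\FF_p^\ast$, and $c^e=1$.
In case (a), the ratio of $u_\ast\delta$ and $v^!1$ is thus the same as for $\hat\Phi\otimes\check\Phi$ applied to $H_\ast(-;N_P)$.
This ratio is $1$ by Proposition \ref{prop:fg}, since $\Ker u\cong\Cok v$ on total homology.

{\it Step 3: summation over bundles.}
This is the usual orbifold construction \cite{FQ} \cite{SW}.
Let $\Bun(K)$ be the finite groupoid of $G$-bundles on $K$.
An integral over a finite groupoid means the sum over isomorphism classes with weights $|\Aut|^{-1}$.
These weights exist in $k$.
Put
\[
Z(K)=\lim_{P\in\Bun(K)}\Phi(K,P)\cong\prod_{[P]}\Phi(K,P)^{\Aut P},\qquad\epsilon(a)=\int_P\epsilon(a(P)).
\]
Averaging over $\Aut P$ shows that this is a Frobenius algebra.
A map $f$ induces a homomorphism by $(f_\ast a)(P)=f_\ast(a(f^\ast P))$.
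By the Fubini formula for finite groupoids, $(f^!b)(Q)$ is the integral of $f^!(b(P))$ over the groupoid of pairs $(P,f^\ast P\cong Q)$.

The groupoid $\Bun(W'')$ is the homotopy fibre product of $\Bun(W)$ and $\Bun(W')$ over $\Bun(Y)$.
Integrating the identity (\ref{adm}) of Step 2 over it, we obtain (\ref{adm}) for the algebras $Z$.
So the assignment
\[
(Y_0\xrightarrow{i_0}W\xleftarrow{i_1}Y_1)\mapsto i_1^!\circ i_{0\ast}
\]
preserves compositions.
It is symmetric monoidal and diffeomorphism invariant by Step 1.
A cylinder goes to the identity, because its two inclusions are homotopic simple homotopy equivalences.

Finally, the value on a closed manifold $M$ is $\epsilon(1)$.
For a bundle $P$, the factor $S(H(M,P))$ contributes $0$ unless $H(M,P)=0$, and then it contributes $\tau^{-e}$.
The remaining factors contribute $|H_\ast(M;N_P)|^2$.
\end{proof}

\subsection{Lens spaces}
\label{sub:lens}

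In the rest of this section, $G=C_m$ is cyclic and $I\subset\ZZ G$ is the augmentation ideal.
Thus $I\otimes\CC$ is the sum of the nontrivial characters.
Bundles on a connected manifold correspond to homomorphisms $\rho:\pi_1\to G$.

We recall two facts from \cite[\S12]{Milnor}.
The chain complex of the universal cover of a lens space of dimension $2d-1$ has rank one in each degree over the group ring.
Its differentials are alternately $t^{r_j}-1$ and the norm element, where the $t^{r_j}$ are generators of $\pi_1$.
Hence
\[
\tau^{-1}=\prod_{j=1}^d(\zeta^{r_j}-1)
\]
at a character $t\mapsto\zeta\neq1$.
Secondly, by Franz's independence theorem, two lens spaces are isometric if an isomorphism of their fundamental groups preserves $|\tau|$ at all nontrivial characters.

\begin{theorem}
\label{thm:lens}
If two lens spaces $L,L'$ of dimension $2d-1\geq3$ have the same value for every torsion datum of case (a), then they are diffeomorphic.
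\end{theorem}
\begin{proof}
Let $m=|\pi_1L|\geq|\pi_1L'|$, and assume $m>1$.
For integers $a_\chi\geq0$, take $V=\bigoplus_{\chi\neq1}\chi^{\oplus ma_\chi}$ and $N=I^{\oplus s}$ with $s>m\max a_\chi$.
Exactly the surjective $\rho$ contribute to (\ref{partition}).
In particular, the case $V=0$ shows that $|\pi_1L'|=m$.
For surjective $\rho$ we have $|H_\ast(L;I_\rho)|=m^d$, so that
\[
Z(L)=m^{2ds-1}\sum_\rho\prod_{\chi\neq1}\big(\tau(L;\chi\rho)^{-2m}\big)^{a_\chi},
\]
and likewise for $L'$.
A finite multiset of vectors is determined by the sums of all monomials over it.
Hence there are isomorphisms $\rho,\rho'$ with $\tau(L;\chi\rho)^{2m}=\tau(L';\chi\rho')^{2m}$ for all $\chi\neq1$.
Franz's theorem completes the proof.
\end{proof}

\subsection{h-cobordisms and stable diffeomorphisms}
\label{sub:hcob}

\begin{theorem}
\label{thm:hcob}
For every $n\geq5$, there is an h-cobordism class of closed $n$-manifolds, orientable if $n$ is odd, on which a TQFT of case (a) takes infinitely many values.
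For all large primes $p\equiv\pm2\pmod 5$, a TQFT of case (b) is non-constant on the same class.
\end{theorem}
\begin{proof}
Take $G=C_5$, a faithful character $\chi$, $V=\chi^{\oplus5}$ and $N=I^{\oplus6}$, reduced modulo $p$ in case (b).
The element $u_0=t+t^{-1}-1$ is a unit of $\ZZ C_5$, with inverse $t^2+t^{-2}-1$.
Two nontrivial characters send it to a root $\phi$ of $x^2+3x+1$, and the other two send it to $\phi^{-1}$.
Moreover,
\[
u_0^3=6(t+t^{-1})-2(t^2+t^{-2})-7\equiv1\pmod2 .
\]

If $n$ is odd, let $M=L(5;1,\dots,1)$, $u=u_0$ and $j=2$.
If $n$ is even, let
\[
M=L(5;1,1)\times\mathbb{RP}^2\times S^{n-5},\qquad u=1+\tfrac12(u_0^3-1)(1+s),\qquad j=3,
\]
where $s$ generates $\pi_1\mathbb{RP}^2$.
This $u$ is a unit of $\ZZ\pi_1M$, whose inverse is given by the same formula with $u_0^{-3}$.
Let $\bar u$ be the image of $u$ under the involution $g\mapsto w_1(g)g^{-1}$.
Every $\rho:\pi_1M\to G$ kills $s$.
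So in both cases
\[
\chi\rho\big(u\,\bar u^{(-1)^{n+1}}\big)=\chi\rho(u_0)^j .
\]

There is an h-cobordism $(W_r;M,M_r)$ whose Whitehead torsion relative to $M$ is $u^r$.
By duality, its torsion relative to $M_r$ is $\bar u^{(-1)^nr}$ (see \cite[\S\S10, 11]{Milnor} and \cite[Chapter 2]{Lueck}).
Exactly the nontrivial $\rho$ contribute to (\ref{partition}).
Computing the Reidemeister torsion of $W_r$ from both ends, we obtain
\[
\tau(M_r;V_\rho)^{-e}=\tau(M;V_\rho)^{-e}\,\chi\rho(u_0)^{\pm5ejr},
\]
with a sign depending only on conventions.
The other factors in (\ref{partition}) are homotopy invariants.
Hence
\[
Z(M_r)=\alpha_0+\alpha_+\theta^r+\alpha_-\theta^{-r},\qquad\theta=\phi^{5ej}.
\]

Each of $\alpha_\pm$ is a sum of two terms of (\ref{partition}) for $M$, or of ten terms if $n=6$.
These terms have the same factor $\tau(M;V_\rho)^{-e}$.
For odd $n$, this is because $(\zeta^{-1}-1)^{5e}=(\zeta-1)^{5e}$.
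For even $n$ the factor is $1$, since $M$ is a product of a $\chi\rho$-acyclic manifold and a manifold of Euler characteristic zero.
Therefore $\alpha_\pm\neq0$, provided that $p>5$ in case (b).

In case (a) we have $|\theta|\neq1$, so that $Z(M_r)$ is unbounded.
In case (b) the polynomial $x^2+3x+1$ is irreducible over $\FF_p$.
Then $\phi^p=\phi^{-1}$ and $\theta=\phi^{-10j}$, which is not $\pm1$ for large $p$.
So $Z(M_r)$ is not constant.
\end{proof}

Two closed $2q$-manifolds are {\it stably diffeomorphic} if they become diffeomorphic after connected sum with the same number of copies of $S^q\times S^q$.
By Kreck \cite[Theorem C]{Kreck}, this holds if they have the same Euler characteristic and admit bordant normal $(q-1)$-smoothings in a common normal $(q-1)$-type.

\begin{theorem}
\label{thm:stable}
For every even $n\geq4$, a TQFT of case (a) separates two stably diffeomorphic closed $n$-manifolds.
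\end{theorem}
\begin{proof}
Even-dimensional h-cobordant manifolds satisfy Kreck's conditions.
So Theorem \ref{thm:hcob} covers $n\geq6$.

Let $n=4$ and let $m$ be a large prime.
For each of the $25$ odd integers $1\leq r\leq49$, let $L_r$ be the $3$-dimensional lens space with fundamental group $C_{2m}$ and $\tau^{-1}=(\zeta-1)(\zeta^r-1)$.
Let $\lambda$ be the nontrivial real line bundle on $BC_{2m}$, and let $X\to BC_{2m}$ be the circle bundle of $\lambda\oplus\mathbb{R}$.
Let $M_r\to L_r$ be its pullback.
Then $M_r$ has Euler characteristic zero and fundamental group $\pi_1X=C_m\times D_\infty$.

The normal $1$-type of $M_r$ is $X\times B\mathrm{Spin}$, with the sum of $-\lambda$ and the universal bundle.
Pulling back the circle bundle along a bordism shows that the class of $M_r$ is determined by the class of $L_r$ in
\[
\Omega_3^{\mathrm{Spin}}(BC_{2m})\cong\ZZ/8\oplus\ZZ/m .
\]
We may change the identification $\pi_1L_r\cong C_{2m}$, which multiplies the second component by an arbitrary nonzero square.
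There are $24$ orbits.
Hence two of the $M_r$ are stably diffeomorphic.

It remains to separate all the $M_r$.
Every $\rho:\pi_1M_r\to C_m$ factors through $\pi_1L_r$.
The circle bundle has a section, whose cofibre is the Thom space of $\lambda$.
So at an $m$-th root of unity $\zeta\neq1$, the chain complex of $M_r$ is an extension of $C_{\ast-1}(L_r;-\zeta)$ by $C_\ast(L_r;\zeta)$.
Since $\zeta+1$ and $\zeta^r+1$ are units of $\ZZ[\zeta]$, we obtain $|H_\ast(M_r;I_\rho)|=m^2$ for $\rho\neq1$.
Writing $-\zeta=\exp(\pi ia/m)$ with $a$ odd and $|a|<m$, we also obtain
\[
\tau(M_r;\zeta)^{-1}=\frac{(\zeta-1)(\zeta^r-1)}{(\zeta+1)(\zeta^r+1)}=\pm\cot\frac{\pi a}{2m}\,\cot\frac{\pi ra}{2m},
\]
up to a sign and a power of $\zeta$.

The absolute value decreases in $|a|$ for $|a|\leq m/r$, and it is $O(m)$ for $|a|>m/r$.
So its maximum is asymptotic to $4m^2/(\pi^2r)$.
Fix $m$ so large that these $25$ maxima are distinct.
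Take $V=\chi^{\oplus mb}$ with $\chi$ faithful, and $N=I^{\oplus(mb+1)}$.
Then $Z(M_r)$ is $\sum_{\zeta\neq1}|\tau(M_r;\zeta)|^{-2mb}$ times a nonzero constant independent of $r$.
For large $b$, these $25$ numbers are distinct.
\end{proof}

\section{Classification of HTQFT's in characteristic zero}
\label{sec:class}

In this section, $k$ is an algebraically closed field of characteristic zero, and HTQFT's are valued in ordinary vector spaces.

\subsection{Path-integrals of spaces with finite homotopy groups}

Let $B$ be a pointed CW-space such that $\pi_0B$ and all $\pi_n(B,b)$ are finite.
Infinitely many of these groups may be nontrivial.
Let $P_NB$ be the $N$-th Postnikov stage, and let $w:\pi_0B\to k^\ast$ be a function.
For a connected $\pi$-finite space $X$, put $|X|=\prod_{i\geq1}|\pi_iX|^{(-1)^i}$.

\begin{Defn}
Let $x\in[K,B]$ be a pointed homotopy class.
Choose $N>\dim K$, and let $X$ be the component of $x$ in $\mathrm{Map}_\ast(K,P_NB)$.
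We define
\[
\mu(x)=|X|\prod_c\big(w(b_c)/|P_NB_{b_c}|\big)^{(-1)^{\dim c}} .
\]
Here $c$ runs over the cells of $K$ other than the basepoint, and $B_{b_c}$ is the component containing $x(c)$.
\end{Defn}

\begin{prop}
The number $\mu(x)$ is well-defined, and the algebras $k^{[K,B]}$ with the forms $\epsilon(a)=\sum_x\mu(x)a(x)$ give an HTQFT $Z_{B,w}$.
\end{prop}
\begin{proof}
The product over cells depends only on the Euler characteristics of the components of $K$.
The fibre of $\mathrm{Map}_\ast(K,P_{N+1}B)\to\mathrm{Map}_\ast(K,P_NB)$ over $x$ is connected, with $i$-th homotopy group $H^{N+1-i}(K,\ast;\pi_{N+1}B)$.
Its cardinality is therefore $\prod_c|\pi_{N+1}B_{b_c}|^{(-1)^{N+1+\dim c}}$.
This cancels the change of the product over cells, so $\mu(x)$ is independent of $N$.

For function algebras, the admissibility of a pushout $L\cup_KL'$ means that
\begin{equation}
\label{mv}
\sum_{y|_L=x,\ y|_{L'}=x'}\mu(y)=\frac{\mu(x)\mu(x')}{\mu(x_0)}
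\end{equation}
whenever $x$ and $x'$ have the same restriction $x_0$ to $K$.
The products over cells are multiplicative in the required way.
The components indexed by the $y$ form the homotopy pullback $X\times_{X_0}X'$, whose total cardinality is $|X||X'|/|X_0|$.
So Lemma \ref{lem:frob} applies.
\end{proof}

\begin{theorem}
\label{thm:class}
Every HTQFT valued in $\mathsf{Vec}_k$ is isomorphic to some $Z_{B,w}$.
The pair $(B,w)$ is unique up to a pointed homotopy equivalence preserving $w$.
\end{theorem}

The proof occupies the rest of the section.
Fix an HTQFT $Z$ and describe it by Lemma \ref{lem:frob}.
For $f:K\to L$ we write $\int_{L/K}=f^!$, and we omit the maps $f_\ast$ from the notation.
Admissibility gives
\begin{equation}
\label{fubini}
\int_{L\cup_KL'/K}aa'=\int_{L/K}a\cdot\int_{L'/K}a',\qquad a\in Z(L),\ a'\in Z(L').
\end{equation}

Put $A=Z(S^0)$.
For a connected pointed $L$, the basepoint gives a map $S^0\to L^+$.
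We define $z(L)=\int_{L^+/S^0}1\in A$ and $z_n=z(S^n)$.
By (\ref{fubini}), we have $z(L\vee L')=z(L)z(L')$.
If $K\vee_vL$ denotes $K$ with $L$ attached at a point $v:S^0\to K$, then $\int_{K\vee_vL/K}1=v_\ast z(L)$.

The element $z_1$ is $\sum a_ia^i$ for dual bases of $A$.
So $\epsilon(z_1a)$ is the trace of the multiplication by $a$.
It follows that $z_1$ is invertible in a local factor of $A$ if and only if this factor is $k$.

\subsection{Dimension reduction}

Let $\TT$ be the circle, and let $Z'(K)=Z(K\wedge\TT^+)$ be the dimension reduction of \cite{Kim}.
We mark its data with a prime.
The dimension of $K$ in $\Cosp$ is $K\wedge\TT^+$, so that $\dim Z(K)=\epsilon'_K(1)$.

\begin{Lemma}
\label{lem:growth}
For a map $K\to Y$, let $Y_r$ be the homotopy pushout of $r$ copies of $Y$ under $K$.
Then $\dim Z(Y_r)$ grows at most exponentially in $r$.
\end{Lemma}
\begin{proof}
By (\ref{fubini}) for $Z'$, we have $\dim Z(Y_r)=\epsilon'_K(y^r)$ for an element $y$ of the finite-dimensional algebra $Z'(K)$.
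So this sequence of integers satisfies a monic linear recurrence over $k$.
A $\QQ$-linear projection $k\to\QQ$ gives one over $\QQ$.
\end{proof}

\begin{Lemma}
\label{lem:deligne}
Let $b:A\to k$ be an algebra homomorphism, and let $M_\ell=S^2\cup_\ell e^3$.
\begin{enumerate}
\item
If $b(z_1)\neq0$, then $b(z_n)\neq0$ for all $n$, and $b(z(M_\ell))=1$ for all large primes $\ell$.
\item
If $b(z_1)=0$, then for all large primes $\ell$, the map $A\to Z((M_\ell\vee M_\ell)^+)$ is not surjective.
\end{enumerate}
\end{Lemma}
\begin{proof}
Linearize the rigid subcategory of $\Cosp$ formed by connected spaces and connected cospans.
Evaluate endomorphisms of the unit by the multiplicative invariant $\bar z=b\circ z$, and divide by the kernel of the resulting trace pairing.
Let $\mathcal{C}$ be the additive idempotent completion of the quotient.
For $J=K\vee K'$, the trace pairing on cospans between $K$ and $K'$ is
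\[
\bar z(L\cup_JL')=b\int_{J^+/S^0}\Big(\int_{L^+/J^+}1\cdot\int_{L'^+/J^+}1\Big).
\]
Hence
\begin{equation}
\label{rank}
\dim\mathrm{Hom}_{\mathcal{C}}(K,K')\leq\dim\big(Z(J^+)\otimes_{A,b}k\big).
\end{equation}
Each space is a retract of any wedge sum containing it.
So Lemma \ref{lem:growth} shows that $\dim\End(X^{\otimes r})$ grows at most exponentially for every $X\in\mathcal{C}$.

We claim that nilpotent endomorphisms have trace zero.
Otherwise some power $f$ of one of them has $\mathrm{tr}f\neq0$ and $\mathrm{tr}f^j=0$ for all $j\geq2$.
The matrix $\mathrm{tr}(\sigma^{-1}\sigma'f^{\otimes r})$, indexed by permutations $\sigma,\sigma'$, is then diagonal and invertible.
This gives $\dim\End(X^{\otimes r})\geq r!$, a contradiction.

Since the trace pairing is nondegenerate, all the endomorphism algebras of $\mathcal{C}$ are semisimple.
So $\mathcal{C}$ is semisimple abelian \cite[Lemma 2]{Jannsen}.
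By Deligne \cite{Del}, a finitely generated symmetric tensor category over $k$, in which the lengths of tensor powers grow at most exponentially, has a symmetric monoidal functor to super vector spaces.
We apply this to the subcategory generated by $S^n$, for $n\geq1$.

The image of the cogroup $S^n$ is a finite-dimensional supercommutative Hopf superalgebra.
By Kostant's structure theorem \cite{Kostant}, it is the algebra of functions on a semidirect product of a finite group $\Gamma$ and an odd vector group.
Let $v_n$ be the dimension of the latter.
The shear equivalence of $S^n\vee S^n$ shows that $\epsilon$ is translation invariant.
So it is a nonzero multiple of the sum of the Berezin integrals over the components.

Let $c:S^n\to\ast$ and $\delta=c^!1$.
Then $\epsilon(\delta a)=c_\ast a$, so $\delta$ is the top exterior class on the identity component with $\epsilon(\delta)=1$.
Let $\psi_\ell$ be induced by the map of degree $\ell$.
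For $\ell$ prime to $|\Gamma|$, we have $\psi_\ell\delta=\ell^{v_n}\delta$.
Composition of cospans gives
\[
\bar z(S^n)=\epsilon(1),\qquad\bar z(S^{n+1})=c_\ast\delta,\qquad\bar z(S^n\cup_\ell e^{n+1})=\epsilon(\psi_\ell\delta)=\ell^{v_n}.
\]
Each of the first two numbers is nonzero if and only if $v_n=0$.
Hence all the $v_n$ are zero if $b(z_1)\neq0$, and all of them are positive otherwise.
This proves (1).

Since $M_\ell$ is a suspension, $M_\ell\wedge\TT^+\simeq M_\ell\vee\Sigma M_\ell$.
So $M_\ell$ has dimension $\ell^{v_2+v_3}$ in $\mathcal{C}$ for large $\ell$.
If the map in (2) is surjective, then $\End_{\mathcal{C}}(M_\ell)=k$ by (\ref{rank}).
The unit is a retract of $M_\ell$, so it is then isomorphic to $M_\ell$.
This forces $v_2=0$, which proves (2).
\end{proof}

\begin{prop}
\label{prop:point}
The algebra $A$ is reduced, and all the $z_n$ are invertible.
\end{prop}
\begin{proof}
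Apply Lemma \ref{lem:deligne} (1) to $Z'$.
For large primes $\ell$, the element $z'(M_\ell)$ is $1$ in each reduced local factor of $A'$.
In the other local factors $z'_1$ is nilpotent.
So $z'(M_\ell)^2(z'_1)^r=(z'_1)^r$ for large $r$.
With $Q=\bigvee^rS^1$, applying $\epsilon'$ gives
\[
\dim Z((M_\ell\vee M_\ell\vee Q)^+)=\dim Z(Q^+).
\]
Thus the split injection $Z(Q^+)\to Z((M_\ell\vee M_\ell\vee Q)^+)$ is an isomorphism.
The map $A\to Z((M_\ell\vee M_\ell)^+)$ is a retract of it, and is also an isomorphism.
By Lemma \ref{lem:deligne} (2), we have $b(z_1)\neq0$ for every $b$.
So $A$ is reduced, and Lemma \ref{lem:deligne} (1) gives the rest.
\end{proof}

\begin{prop}
\label{prop:reduced}
Every algebra $Z(K)$ is reduced.
\end{prop}
\begin{proof}
We first show that $\int_{Y/K}$ preserves nilpotent elements for $Y=K\vee_vS^n$ and $n\geq1$.
Suppose that $a$ is nilpotent and $x(\int_{Y/K}a)\neq0$ for a character $x$ of $Z(K)$.
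Replacing $a$ by a power, we may assume that $x(\int_{Y/K}a^j)=0$ for $j\geq2$.

For a permutation $\sigma$ of $r$ letters, let $\nabla_\sigma:Y_{2r}\to Y_r$ send the spheres numbered $i$ and $r+\sigma(i)$ to the $i$-th sphere.
Let $\alpha\in Z(Y_r)$ be the product of the $r$ images of $a$.
The homotopy pushout of $\nabla_\sigma$ and $\nabla_{\sigma'}$ is $K$ with one copy of $S^n\wedge\TT^+\simeq S^n\vee S^{n+1}$ attached at $v$ for each cycle $\gamma$ of $\sigma^{-1}\sigma'$.
So (\ref{fubini}) gives
\[
x\Big(\int_{Y_{2r}/K}\nabla_\sigma^!\alpha\cdot\nabla_{\sigma'}^!1\Big)=\prod_\gamma x(v_\ast z_{n+1})\;x\Big(\int_{Y/K}a^{|\gamma|}\Big).
\]
By Proposition \ref{prop:point}, this matrix is diagonal and invertible.
Hence $\dim Z(Y_{2r})\geq r!$, contrary to Lemma \ref{lem:growth}.

We now argue by induction on cells.
A $0$-dimensional space gives a tensor power of $A$.
Let $K'=K\cup e^n$ with $n\geq1$ and $Z(K)$ reduced, and let $i:K\to K'$ be the inclusion.
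Let $a\in Z(K')$ be nilpotent.
The pushout $K'\cup_KK'$ is equivalent to $K'\vee_vS^n$ under the first copy of $K'$.
By admissibility and the first part, $i_\ast i^!a$ is nilpotent.
It lies in the image of a finite product of fields, so it is zero.
Therefore
\[
(i^!a)^2=i^!(a\cdot i_\ast i^!a)=0,
\]
and $\epsilon(a)=\epsilon(i^!a)=0$.
The nondegenerate form $\epsilon$ vanishes on the nilradical, so this ideal is zero.
\end{proof}

\subsection{Reconstruction of the target space}

\begin{proof}[Proof of Theorem \ref{thm:class}]
By Proposition \ref{prop:reduced}, $Z(K)=k^{\mathcal{F}(K)}$ for a contravariant functor $\mathcal{F}$ to finite sets, which sends wedge sums to products.
The form is given by nonzero weights $\mu(x)$, and they satisfy (\ref{mv}).
The right side of (\ref{mv}) is nonzero.
So compatible classes on $L$ and $L'$ always extend to $L\cup_KL'$.

{\it Representability.}
We follow the method of Brown (cf. \cite{Adams}).
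By a class on an infinite complex we mean a compatible family of classes on its finite subcomplexes.
Start with $B_0=\ast$.
Suppose that $B_j$ and a class $u_j$ on it are given.
For every finite pair $(L,K)$, cellular map $f:K\to B_j$ and $y\in\mathcal{F}(L)$ with $y|_K=f^\ast u_j$, attach $L$ along $f$.
Call the result $B_{j+1}$.

On a cofinal family of its finite subcomplexes, the classes extending $u_j$ and the relevant $y$ form nonempty finite sets.
Their inverse limit is nonempty, and we choose $u_{j+1}$ in it.
For $B=\bigcup B_j$ we obtain a natural map $[K,B]\to\mathcal{F}(K)$.
The pair $(K,\ast)$ shows that it is surjective, and the pair $(K\wedge[0,1]^+,K\vee K)$ shows that it is injective.

{\it Finiteness.}
The set $\pi_0B=\mathcal{F}(S^0)$ is finite.
The set $\mathcal{F}((\bigvee^rS^n)^+)$ contains the set of $\pi_1(B,b)$-orbits on $\pi_n(B,b)^r$.
If $\pi_n(B,b)$ were infinite, there would be at least as many orbits as partitions of a set with $r$ elements.
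This contradicts Lemma \ref{lem:growth}.

{\it The weights.}
Let $w$ be the restriction of $\mu$ to $\pi_0B$.
The theory $Z_{B,w}$ has the same restriction.
So it suffices to show that $B$ and $w$ determine $\mu$.

Let $Y=K\vee_vS^n$, let $\xi:K\to B$, and put $b=\xi(v)$ and $\pi=\pi_n(B,b)$.
We claim that
\begin{equation}
\label{haar}
\Big(\int_{Y/K}a\Big)(\xi)=\frac{z_n(b)}{|\pi|}\sum_{g\in\pi}a(\xi\vee g).
\end{equation}
By admissibility, neither side changes if we enlarge $(K,\xi)$.
So we may assume that $\pi_n(K,v)\to\pi$ is surjective.
Both sides are functionals supported on the classes $[\xi\vee g]$.
Both are invariant under the equivalences of $Y$ under $K$ which multiply the sphere by an element of $\pi_n(K,v)$, and these permute the classes transitively.
Both send $1$ to $z_n(b)$.
This proves (\ref{haar}).

Let $K'=K\cup e^n$ with $n\geq1$, and let $x'\in[K',B]$ restrict to $x$.
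Apply the admissibility of $K'\cup_KK'\simeq K'\vee_vS^n$ to the indicator function of $x'$, and evaluate at $x'$.
By (\ref{haar}),
\[
\mu(x')/\mu(x)=z_n(b)\,r(x'),
\]
where $r(x')$ is a rational number determined by $B$, the pair $(K',K)$ and $x'$.
So the weights on $n$-dimensional spaces are determined by $w,z_1,\dots,z_n$.
For the constant map $b$ on the pair $((D^n)^+,(S^{n-1})^+)$, we have $r(x')=1$ and $\mu(x')=w(b)$.
So $z_n(b)$ is determined by $w$ and the weights in dimension $n-1$.
By induction, $Z\cong Z_{B,w}$.

{\it Uniqueness.}
An isomorphism $Z_{B,w}\cong Z_{B',w'}$ preserves the products and the forms.
It gives a natural bijection $[-,B]\cong[-,B']$ on finite complexes, which carries $w$ to $w'$.
Both spaces have models with finite skeleta, for example minimal Kan complexes.
Applying the bijection to the skeleta, we obtain maps $B\to B'$ and $B'\to B$.
Their composites are homotopic to the inclusion on every skeleton, so they are homotopy equivalences.
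\end{proof}

\begin{remark}
By Example \ref{ex:periodic}, Theorem \ref{thm:class} fails for super vector spaces and in positive characteristic.
We do not have a classification in these two cases.
\end{remark}

\end{document}
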